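\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RW}{\mathrm{RW}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bC}{\boldsymbol{C}}
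\newcommand{\bI}{\boldsymbol{I}}
\newcommand{\bJ}{\boldsymbol{J}}

\title{Quasipolynomial Correlation Bounds for Boolean PTFs\\ via Local Shattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a polynomial-time computable function on $n$ bits has correlation at most $2^{-\Omega(\log^2 n/\log(d\log n))}$ with every degree-$d$ polynomial threshold function, for all $d$ up to $n^{\Omega(1)}$. For $d\ge\log n$ the best earlier bound was $O(d/\sqrt n)$. As a consequence, Boolean polynomial threshold functions of degree $n^{o(1)}$ can be fooled with seed length $n^{o(1)}$ and error $n^{-\omega(1)}$.

The proof rests on a \emph{Local Shattering Theorem}: a random subcube is extremely unlikely to contain all the sign patterns of a large collection of low-degree polynomials.
\end{abstract}

\tableofcontents

\section{Introduction}

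We study polynomial threshold functions of large degree over the Boolean cube. We ask how well they can predict an explicit function, and how few random bits it takes to fool them.

A \emph{degree-$d$ polynomial threshold function} (PTF) is a function $g=\sign(p)$ on $\bits^n$, where $p$ is a real polynomial of degree at most $d$ and $\sign(0)=1$. The \emph{correlation} of two functions $f,g$ is $|\E[fg]|$, taken under the uniform distribution. An \emph{$\eps$-PRG with seed length $s$} for degree-$d$ PTFs is a map $\mathrm{Gen}:\bits^s\to\bits^n$ such that $|\E[g\circ\mathrm{Gen}]-\E[g]|\le\eps$ for every such $g$. All logarithms are in base $2$.

Our hard function is the function $\RW_n$ of Razborov and Wigderson~\cite{RW93}, a generalized inner product of parities (Definition~\ref{def:RW}). It is computable in polynomial time.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for all sufficiently large $n$ and all $1\le d\le n^c$, every degree-$d$ PTF $g:\bits^n\to\bits$ satisfies
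\[
|\E[\RW_n\cdot g]|\le 2^{-c\log^2 n/\log(d\log n)}.
\]
\end{theorem}

Nothing is assumed about the number or size of the coefficients. The bound is $n^{-\omega(1)}$ for every $d=n^{o(1)}$, and it is $n^{-\Omega(\log n/\log\log n)}$ for polylogarithmic $d$. To our knowledge, for $d\ge \log n$ no explicit function was known to have correlation $o(1/\sqrt n)$. The Nisan--Wigderson construction~\cite{NW94} turns Theorem~\ref{thm:main} into a generator.

\begin{theorem}\label{thm:prg}
Let $n\ge2$, $1\le d\le n$ and $0<\eps<1/2$, and put $D=d\log(n/\eps)$. There is an $\eps$-PRG for degree-$d$ PTFs on $\bits^n$, computable in time $\poly(n/\eps)$, with seed length
\[
2^{O(\sqrt{\log D\,\cdot\,\log(n/\eps)})}.
\]
In particular, the seed length is at most $D^{O(t)}(n/\eps)^{1/t}$ for every $t\ge1$.
\end{theorem}

\subsection{Prior work}

Aspnes, Beigel, Furst and Rudich~\cite{ABFR94} proved that parity has correlation $O(d/\sqrt n)$ with degree-$d$ PTFs. When $d$ is below a small constant times $\log n$, multiparty communication complexity gives exponentially small bounds~\cite{BNS92,Nis93,ST18}. That method needs $d+1$ players, and it fails once there are $\log n$ of them. Servedio and Tan~\cite[Sec.~1.3]{ST18} point out that this barrier, best known for polynomials over $\mathbb{F}_2$, stands for PTFs as well.

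Over $\mathbb{F}_2$ the barrier was recently broken by Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{CHL26}. They prove exponentially small correlation bounds for Boolean-valued polynomials over any field. Their theorem does not extend to signs of real polynomials: over $\R$ it applies to parity, and parity has correlation $\Theta(1/\sqrt n)$ with majority. Also recently, the asymptotic Gotsman--Linial conjecture was proved~\cite{OAI26}: degree-$d$ PTFs have average sensitivity at most $8d\sqrt n$. As a correlation bound, this again gives $O(d/\sqrt n)$ for parity.

Generators for Boolean PTFs were given by Meka and Zuckerman~\cite{MZ13} and Kane~\cite{Kan12}. Others follow from generators for depth-two circuits~\cite{LVW93,Vio07,ST18}. All of these are trivial once $d$ exceeds a constant times $\log n$. For the special case of Gaussian inputs, O'Donnell, Servedio, Tan and Kane~\cite{OSTK21}, and independently Kelley and Meka~\cite{KM21}, reached seed length $\poly(d/\eps)\log n$. A seed length of that form, even over the cube, says nothing when $\eps\le1/n$. Theorem~\ref{thm:prg} is aimed at this low-error regime. See Table~\ref{tab:prior}.

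\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|l|l|}
\hline
Reference & Correlation bound & Useful range of $d$\\ \hline
\cite{ABFR94} & $O(d/\sqrt n)$ & $d=o(\sqrt n)$\\
\cite{BNS92,Nis93,ST18} & $\exp(-n^{\Omega(1)})$ & $d\le c\log n$\\
\textbf{This work} & $2^{-\Omega(\log^2n/\log(d\log n))}$ & $d\le n^c$\\ \hline\hline
Reference & Seed length & Useful range of $d$\\ \hline
\cite{MZ13} & $(d/\eps)^{O(d)}\log n$ & $d\le c\log n/\log\log n$\\
\cite{Kan12} & $O_d(1)\cdot\poly(1/\eps)\log n$ & slightly superconstant\\
\cite{LVW93,Vio07} & $2^{O(\sqrt{d\log n+\log(1/\eps)})}$ & $d\le c\log n$\\
\cite{ST18} & $2^{O(\sqrt{d\log n})}+\mathrm{polylog}(1/\eps)$ & $d\le c\log n$\\
\cite{OSTK21,KM21} (Gaussian) & $\poly(d/\eps)\log n$ & $d\le n^c$\\
\textbf{This work} & $2^{O(\sqrt{\log(d\log(n/\eps))\log(n/\eps)})}$ & $d\le n^c$\\ \hline
\end{tabular}
\caption{Correlation bounds and generators for degree-$d$ PTFs. Here $c>0$ is a small constant.}
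\label{tab:prior}
\end{table}

\subsection{Motivations}

\paragraph{Circuit lower bounds.}
Correlation bounds give lower bounds for circuits with a majority gate on top~\cite{HMP93}. The bound of~\cite{ABFR94} shows only that a majority of degree-$d$ PTFs needs $\Omega(\sqrt n/d)$ of them to compute parity. Theorem~\ref{thm:main} gives a superpolynomial bound for all $d=n^{o(1)}$. It also applies to threshold-of-$\mathsf{AC}^0$ circuits far larger than the size $n^{c\log n}$ handled in~\cite{Vio07,ST18}.

\begin{corollary}\label{cor:circuits}
\emph{(i)} For $d\le n^c$, if $\RW_n$ is a majority of $s$ degree-$d$ PTFs, then $s\ge2^{\Omega(\log^2n/\log(d\log n))}$.

\emph{(ii)} For every $h$ there is $c_h>0$ with the following property. If $n\le s\le2^{n^{c_h}}$, then every linear threshold function of depth-$h$ $\mathsf{AC}^0$ circuits of total size $s$ has correlation at most $2^{-\Omega_h(\log^2n/\log\log s)}$ with $\RW_n$.
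\end{corollary}

\paragraph{How much room is left.}
Suppose $f:\bits^n\to\bits$ is determined by the value of a degree-$d$ polynomial $P$ that takes at most $s$ values. Some event $P=v$ has probability at least $1/s$, and $f$ is constant on it. Its indicator is $(1+g)/2$ for a degree-$2d$ PTF $g$. Hence $g$ or a constant has correlation at least $1/s$ with $f$.

This has two consequences. First, replacing each parity in $\RW_n$ by the corresponding sum gives such a $P$ of degree at most $(\log n)/2$ with $s=n^{O(\log n)}$. So for polylogarithmic $d\ge\log n$, the exponent in Theorem~\ref{thm:main} is tight up to a factor $O(\log\log n)$. Second, a bound of $n^{-\omega(\log n)}$ for polylogarithmic degree, for any function, would improve on the lower bound of~\cite{RW93} for $\mathsf{SYM}\circ\mathsf{AND}$ circuits of polylogarithmic bottom fan-in. An exponentially small bound would place the function outside $\mathsf{ACC}^0$~\cite{BT94}.

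We do not obtain such bounds. Nor do we obtain a seed length logarithmic in $n$, so for constant $d$ and $\eps$ the generator of~\cite{MZ13} remains better than ours.

\subsection{Our key new tool: the Local Shattering Theorem}

The Local Hyperconcentration Theorem of~\cite{OSTK21} says that a low-degree Gaussian polynomial is nearly constant on most small neighborhoods. Any statement of this kind fails on a polynomially small fraction of neighborhoods, because some neighborhoods meet the zero set. To get below polynomially small error we must say something about those neighborhoods too. We show that they are rarely \emph{complicated}.

\begin{theorem}[Simplified Local Shattering Theorem, see Theorem~\ref{thm:shatter}]\label{thm:shatter-simple}
Let $2\le d\le n^c$ and $M\ge100\log n$. Let $p_1,\dots,p_M$ be polynomials of degree at most $d$ with $1\le|p_k|\le2^d$ on $\bits^n$. Leave each coordinate free with probability $n^{-3/4}$, and fix the others at random. The probability that all $2^M$ sign patterns of $(p_1,\dots,p_M)$ occur on the resulting subcube is at most $2^{-\Omega(M\log n/\log d)}$.
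\end{theorem}

Here is the geometric intuition. By Warren's theorem~\cite{War68}, $M$ polynomials of degree $d$ need about $M/\log d$ dimensions to realize all sign patterns. So a small neighborhood containing all the patterns should lie near a set of codimension $M/\log d$, and each unit of codimension should cost a factor $n^{-\Omega(1)}$ in probability.

The proof replaces this picture by a dimension count. Each pattern forces its own large subspace of polynomials of degree slightly below $n/2$, and there is no room for all of these subspaces. This gains a factor $2^{-\Omega(M)}$ from a restriction of rate $1/\poly(d)$. A maximal inequality then lets us collect the same gain at $\Omega(\log n/\log d)$ successive scales.

Counting dimensions of polynomial spaces on subsets of the cube goes back to Smolensky~\cite{Smo93}; see also~\cite{RBG01,NiW15}. Our Lemma~\ref{lem:rank} compares a rank with a Hilbert--Schmidt norm. It is close in spirit to~\cite{OAI26} and to the influence bound for rational functions presented in~\cite{Gre26}, although we do not use those results. Building one strong restriction from many weak ones is also the strategy of~\cite[Sec.~5]{OSTK21}, where it is credited to Wigderson.

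\subsection{Overview of the framework we use}

\paragraph{Razborov--Wigderson.}
The argument of~\cite{RW93} applies a random restriction that makes the approximator simple and keeps the hard function hard. It then applies Cauchy--Schwarz about $\log n$ times, as in~\cite{BNS92}, until the approximator disappears. A PTF of degree $d\gg\log n$ can survive both steps.

\paragraph{A gain in every Cauchy--Schwarz step.}
We do not try to make the approximator disappear. After $i$ steps we have an average of a product of $M=2^i$ copies of $fg$, where $f$ is the hard function and $g$ is the approximator. We take the next step inside a random subcube.

If some sign pattern of the $M$ copies of $g$ is missing from that subcube, then their product is a combination of products of fewer copies. Each such term contains a bare copy of $f$, which makes it negligible. So only subcubes containing all the patterns contribute, and by local shattering these are very rare. Cauchy--Schwarz on a rare event is far from tight: it gains a factor $2^{\Omega(\log n/\log(d\log n))}$ per copy. Over $\Omega(\log n)$ steps, these gains multiply to the bound in Theorem~\ref{thm:main}.

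\paragraph{Large coefficients.}
Local shattering needs a margin, so we run this argument for bounded rational functions. The sign of $p$ is an integral of such functions, one for each order of magnitude of $|p|$. There may be $n^{\Theta(d)}$ orders of magnitude. A second dimension count shows that a random subcube sees only $\poly(n)$ of them.

\section{The high-level structure of our proof}\label{sec:structure}

From now on $n$ is sufficiently large, and random variables are written in boldface. A \emph{subcube} is obtained from a cube by fixing some coordinates; we identify it with the cube on its free coordinates. For a cube $B$, we draw $\bC\sim\calR_\alpha(B)$ by leaving each coordinate of $B$ free with probability $\alpha$ and otherwise fixing it uniformly, all independently. We omit $B$ when it is the whole cube. A uniform point of $\bC$ is uniform in $B$. If $\bB\sim\calR_\alpha$ and $\bC\sim\calR_{\alpha'}(\bB)$, then $\bC\sim\calR_{\alpha\alpha'}$.

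\begin{definition}[Local box norms]\label{def:box}
Let $X=X_1\times\dots\times X_j$ be a product of cubes, called \emph{blocks}, and let $0\le i\le j$. A random \emph{$i$-box at rate $\alpha$} is drawn as follows. For each $b\le i$, draw $\bC_b\sim\calR_\alpha(X_b)$ and two independent uniform points $\bx_b^0,\bx_b^1\in\bC_b$. For each $b>i$, draw one uniform point $\bx_b\in X_b$. The vertices of the box are
\[
\bx^\omega=(\bx_1^{\omega_1},\dots,\bx_i^{\omega_i},\bx_{i+1},\dots,\bx_j),\qquad\omega\in\{0,1\}^i.
\]
For $F:X\to\R$, put $\|F\|_{i,\alpha}=\big|\E\prod_\omega F(\bx^\omega)\big|^{1/2^i}$. For $i\ge1$ the expectation is nonnegative, being an average of squares.
\end{definition}

\begin{definition}
A \emph{degree-$d$ quotient} on a cube is a function $y=P/Q$ with values in $[0,1]$, where $P,Q$ have degree at most $d$ and $Q>0$ on the cube.
\end{definition}

The restriction of a degree-$d$ quotient to a subcube is again a degree-$d$ quotient. Theorem~\ref{thm:main} follows from the next two results.

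\begin{theorem}[Correlation with quotients]\label{thm:quotient}
Let $X$ be a product of $j\le\log n$ cubes, each of dimension at most $n$. Suppose $f:X\to\bits$ satisfies $\|f\|_{j,\alpha}\le2^{-2^{j+1}\log^2n}$ for $\alpha=n^{-3/4}$. Then every degree-$d$ quotient $y$ on $X$ satisfies
\[
|\E[fy]|\le2^{-(j-i_0)S/200},\qquad\text{where}\quad i_0=\lceil\log(100\log n)\rceil,\quad S=\Big\lfloor\frac{\log n}{16\log(1000d\lceil\log^4n\rceil)}\Big\rfloor.
\]
\end{theorem}

\begin{theorem}[Few magnitudes]\label{thm:windows}
Let $p:\bits^n\to\R$ have degree at most $d\le n^{1/30}$ and satisfy
\begin{equation}\label{eq:weights}
1\le|p(x)|<2^{(n+1)^{2d}}\qquad\text{for all }x.
\end{equation}
For $t=0,1,2,\dots$, call $W_t=\{x:tn^3\le\log|p(x)|<(t+1)n^3\}$ a \emph{window}. Then $\bB\sim\calR_{n^{-2/3}}$ meets $O(n^2)$ windows in expectation.
\end{theorem}

Condition~\eqref{eq:weights} costs nothing, by the following standard fact (proved in Appendix~\ref{app:omitted}).

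\begin{fact}\label{fact:weights}
Every degree-$d$ PTF is $\sign(p)$ for some $p$ of degree at most $d$ satisfying~\eqref{eq:weights}.
\end{fact}

\begin{definition}[The hard function]\label{def:RW}
Let $j=\lfloor(\log n)/60\rfloor$, $w=\lceil3n^{11/12}\rceil$ and $G=\lfloor n/(jw)\rfloor$. Split the $n$ coordinates into $j$ blocks, each containing $G$ disjoint groups of $w$ coordinates. Leftover coordinates go into the first block and are ignored. Let $\mathrm{par}_{b,k}(x)\in\{0,1\}$ be the parity of the number of $-1$'s in group $k$ of block $b$. Then
\[
\RW_n(x)=(-1)^{\sum_{k=1}^G\prod_{b=1}^j\mathrm{par}_{b,k}(x)}.
\]
\end{definition}

\begin{lemma}\label{lem:RW}
If $\alpha\ge1/w$, then $\|\RW_n\|_{j,\alpha}^{2^j}\le2^{-G/4^j}$.
\end{lemma}

\begin{proof}
This is the usual calculation for generalized inner product~\cite{BNS92}. Let $\boldsymbol{\delta}_{b,k}\in\{0,1\}$ indicate that the parity of group $k$ differs between $\bx_b^0$ and $\bx_b^1$. These indicators are independent, and each has mean $\theta=(1-(1-\alpha)^w)/2\in[1/4,1/2]$. We have $\prod_\omega\RW_n(\bx^\omega)=(-1)^{\sum_k\prod_b\boldsymbol{\delta}_{b,k}}$. Its expectation is $(1-2\theta^j)^G\le2^{-G/4^j}$.
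\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $f=\RW_n$ and $g=\sign(p)$, with $p$ as in Fact~\ref{fact:weights}. Let $\alpha_0=n^{-2/3}$, $N=\lceil2n^{1/3}\rceil$ and $\alpha=N^{-3/4}$, and draw $\bB\sim\calR_{\alpha_0}$. Call a subcube $B$ \emph{good} if it has at most $N$ free coordinates and
\[
\|f|_B\|_{j,\alpha}^{2^j}\le2^{-2\cdot4^j\log^2N}.
\]
The first condition fails with probability at most $e^{-n^{1/3}/3}$, by the Chernoff bound. For the second, note that $\alpha_0\alpha\ge1/w$. Lemma~\ref{lem:RW} therefore gives
\[
\E\|f|_{\bB}\|_{j,\alpha}^{2^j}=\|f\|_{j,\alpha_0\alpha}^{2^j}\le2^{-G/4^j}.
\]
We have $G\ge n^{1/13}$ and $4^j\le n^{1/30}$. By Markov's inequality, $\bB$ is good except with probability $2^{-n^{\Omega(1)}}$.

Fix a good $B$, and apply Theorem~\ref{thm:quotient} to $f|_B$ with $N$ in place of $n$ and $2d$ in place of $d$. Here $j-i_0=\Omega(\log n)$. Also $S=\Omega(\log n/\log(d\log n))$, provided $d\le n^c$ for a small enough $c$. So there is an absolute constant $c_1>0$ such that, for every degree-$2d$ quotient $y$,
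\begin{equation}\label{eq:xi}
\Big|\E_{\bx\in B}[f(\bx)y(\bx)]\Big|\le\xi:=2^{-c_1\log^2n/\log(d\log n)}.
\end{equation}

For real $s$, define
\[
\psi_s(x)=\frac{2e^sp(x)}{e^{2s}+p(x)^2}=\frac{g(x)}{\cosh(s-\ln|p(x)|)}.
\]
Both $(1+\psi_s)/2$ and the constant $1$ are degree-$2d$ quotients, so $|\E_B[f\psi_s]|\le3\xi$. Since $\int_\R ds/\cosh s=\pi$, we have $g(x)=\frac1\pi\int_\R\psi_s(x)\,ds$.

Let $A_B$ be the set of $s$ within distance $n$ of $\ln|p(x)|$ for some $x\in B$. Restricting the integral to $A_B$ changes it by at most $2e^{-n}$ at every $x\in B$. If $B$ meets $\nu(B)$ windows, then $A_B$ has length at most $\nu(B)(n^3\ln2+2n)\le\nu(B)n^3$. Hence
\[
\Big|\E_B[fg]\Big|\le\nu(B)\,n^3\xi+2e^{-n}.
\]
Averaging over $\bB$ and using Theorem~\ref{thm:windows} gives $|\E[fg]|\le O(n^5)\,\xi+2^{-n^{\Omega(1)}}$. If $c$ is small enough and $d\le n^c$, then $\xi\le n^{-12}$, and the right-hand side is at most $\xi^{1/2}$. Taking also $c\le c_1/2$ finishes the proof.
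\end{proof}

Sections~\ref{sec:prelim} and~\ref{sec:rank} develop our tools, and Section~\ref{sec:shatter} proves the Local Shattering Theorem. Theorems~\ref{thm:quotient} and~\ref{thm:windows} are proved in Sections~\ref{sec:quotient} and~\ref{sec:windows}. Theorem~\ref{thm:prg} and Corollary~\ref{cor:circuits} are standard deductions, given in Appendix~\ref{app:omitted}.

\section{Probabilistic preliminaries}\label{sec:prelim}

\subsection{Noise}

We follow the notation of~\cite{OD14}. Inner products and $2$-norms of functions are taken under the uniform distribution, and $\chi_S(x)=\prod_{i\in S}x_i$. The noise operator is $\T_\rho F=\sum_S\rho^{|S|}\widehat F(S)\chi_S$. Equivalently, let $\bJ$ contain each coordinate independently with probability $1-\rho$. Then $\T_\rho F(x)$ is the expected average of $F$ over the subcube through $x$ with free set $\bJ$. The norm $\|\T_\rho F\|_2$ is nondecreasing in $\rho\in[0,1]$. If $(\bx,\bx')$ is a $\rho^2$-correlated pair, then $\E[F(\bx)F'(\bx')]=\langle\T_\rho F,\T_\rho F'\rangle$.

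\subsection{Local box norms}

Fix the rate $\alpha$ and drop it from the notation. For any functions $(F_\omega)_{\omega\in\{0,1\}^i}$,
\begin{equation}\label{eq:GCS}
\Big|\E\prod_\omega F_\omega(\bx^\omega)\Big|\le\prod_\omega\|F_\omega\|_i .
\end{equation}
Indeed, conditioned on the subcubes $\bC_b$ and on the points $\bx_b$ with $b>i$, this is the Gowers--Cauchy--Schwarz inequality for box norms (see~\cite{Gow07}; it follows from $i$ applications of Cauchy--Schwarz). H\"older's inequality removes the conditioning. Expanding a product and applying~\eqref{eq:GCS} shows that $\|\cdot\|_i$ satisfies the triangle inequality. Clearly $\|F\|_i\le\max|F|$.

Now let $i<j$. Write the vertices of an $i$-box as $\bx^\omega=(\bv^\omega,\bu)$, where $\bu\in X_{i+1}$ and $\bv$ records the choices in all other blocks. For a subcube $C$ of $X_{i+1}$, put
\[
\Delta(v,C)=\E_{\bu\in C}\prod_\omega F_\omega(v^\omega,\bu).
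\]
Let $\bC\sim\calR_\alpha(X_{i+1})$. Then $\E[\Delta(\bv,\bC)^2]$ is an average over $(i+1)$-boxes, with $F_\omega$ placed at both $(\omega,0)$ and $(\omega,1)$. Thus
\begin{equation}\label{eq:doubling}
\E[\Delta(\bv,\bC)]=\E\prod_\omega F_\omega(\bx^\omega),\qquad\E[\Delta(\bv,\bC)^2]\le\prod_\omega\|F_\omega\|_{i+1}^2 .
\end{equation}
In particular $\|F\|_i\le\|F\|_{i+1}$.

\subsection{A maximal inequality}

The next lemma says that an adversary who controls a few random coordinates cannot increase the mean of a function by much more than its $2$-norm allows. The induction is the one used for hypercontractivity (see~\cite[Ch.~9--10]{OD14}).

\begin{lemma}\label{lem:maximal}
Let $F:\bits^\ell\to[0,\infty)$ and $q\ge2$. For $I\subseteq[\ell]$, put $F^*(I)=\max_{z\in\bits^I}\E[F(\bx)\mid\bx_I=z]$. If $\bI$ contains each coordinate independently with probability $\alpha$, then
\[
\E[F^*(\bI)^q]^{1/q}\le(1+4^q\alpha^2)^{\ell/2}\,\|F\|_2 .
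\]
\end{lemma}

\begin{proof}
Put $A=1+4^q\alpha^2$. The case $\ell=0$ is trivial. For $\ell=1$ we may scale $F$ so that its values are $1\pm t$, with $0\le t\le1$. By convexity $(1+t)^q\le1+2^qt$. So
\[
\E[F^*(\bI)^q]^{1/q}\le(1+\alpha2^qt)^{1/q}\le1+\alpha2^qt\le A^{1/2}(1+t^2)^{1/2}=A^{1/2}\|F\|_2 .
\]
For $\ell>1$, let $F_+$ and $F_-$ be the two restrictions of the first coordinate, and let $\bI'=\bI\setminus\{1\}$. If $1\in\bI$, then $F^*(\bI)$ is the maximum of $F_+^*(\bI')$ and $F_-^*(\bI')$. Otherwise it is at most their average. The case $\ell=1$ therefore gives
\[
\E[F^*(\bI)^q\mid\bI']\le\Big(A\cdot\frac{F_+^*(\bI')^2+F_-^*(\bI')^2}{2}\Big)^{q/2}.
\]
Take expectations, and apply the triangle inequality in $L^{q/2}$ followed by the inductive hypothesis. This yields $\E[F^*(\bI)^q]^{2/q}\le A^\ell(\|F_+\|_2^2+\|F_-\|_2^2)/2=A^\ell\|F\|_2^2$.
\end{proof}

We use the maximal inequality through the following consequence. Suppose that we pick one point from each subcube in a family, in any way at all. Then the resulting measure is well spread after a little noise.

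\begin{lemma}[Witnesses are spread out]\label{lem:witness}
Consider a cube of dimension $\ell\le n$. Let $q\ge2$ and $0<\alpha\le\lambda<1$ satisfy $n4^q(\alpha/\lambda)^2\le1$. Let $\calF$ be a family of subcubes, each of which meets a set $Z$. Put
\[
r=\Pr_{\bC\sim\calR_\alpha}[\bC\in\calF],\qquad r(B)=\Pr_{\bC\sim\calR_{\alpha/\lambda}(B)}[\bC\in\calF],
\]
and suppose $r(B)\le R$ for every subcube $B$. Then there is a function $\mu\ge0$, supported on $Z$, with
\[
\E[\mu]=r\qquad\text{and}\qquad\|\T_{1-\lambda}\mu\|_2^2\le e\,r\,R^{1-2/q}.
\]
\end{lemma}

\begin{proof}
For each $C\in\calF$ pick a point $z(C)\in C\cap Z$. Let $\bC\sim\calR_\alpha$ and define $\mu(x)=2^\ell\Pr[\bC\in\calF,\ z(\bC)=x]$. Then $\E[\mu]=r$. Define $\lambda_0\in[0,\lambda]$ by $1-\lambda=(1-\lambda_0)(1-\alpha)$, and put $F=\T_{1-\lambda_0}\mu\ge0$. Since $\|\T_{1-\lambda}\mu\|_2\le\|F\|_2$, it suffices to bound
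\[
\|F\|_2^2=\langle\mu,\T_{1-\lambda_0}F\rangle=\E\big[\mathbf 1[\bC\in\calF]\cdot(\T_{1-\lambda_0}F)(z(\bC))\big].
\]

Let $\bI$ be the free set of $\bC$, and let $\bJ$ be an independent random set of rate $\lambda_0$. Let $\bB\supseteq\bC$ be the subcube with free set $\bI\cup\bJ$. Then $\bB\sim\calR_\lambda$, and given $\bB$ we have $\bC\sim\calR_{\alpha/\lambda}(\bB)$. Also, given $\bB$, the set $\bI'=\bI\setminus\bJ$ contains each free coordinate of $\bB$ independently, with probability $\alpha(1-\lambda_0)/\lambda\le\alpha/\lambda$.

The subcube through $z(\bC)$ with free set $\bJ$ is obtained from $\bB$ by fixing the coordinates in $\bI'$. So the average of $F$ over it is at most $(F|_{\bB})^*(\bI')$. Conditioned on $\bB$, apply H\"older's inequality and Lemma~\ref{lem:maximal}, whose constant is at most $e^{1/2}$. Then apply Cauchy--Schwarz over $\bB$:
\begin{align*}
\|F\|_2^2\le\E\big[\mathbf 1[\bC\in\calF]\,(F|_{\bB})^*(\bI')\big]
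&\le e^{1/2}\,\E\big[r(\bB)^{1-1/q}\,\|F|_{\bB}\|_2\big]\\
&\le e^{1/2}\,\E\big[r(\bB)^{2-2/q}\big]^{1/2}\,\|F\|_2 .
\end{align*}
Finally, $\E[r(\bB)^{2-2/q}]\le R^{1-2/q}\,\E[r(\bB)]=R^{1-2/q}\,r$.
\end{proof}

\section{Bounding Hilbert functions by noise stability}\label{sec:rank}

For a subset $Z$ of a cube, let $h_k(Z)$ be the dimension of the space of functions on $Z$ that are restrictions of polynomials of degree at most $k$. We show that a set carrying a well-spread measure has large $h_k$, for a suitable $k$. The dimension is larger still if a low-degree vector-valued polynomial distinguishes nearby points of the set. For a nowhere-zero $\Phi:\bits^\ell\to\R^m$, write $\bar\Phi(x)=\Phi(x)/|\Phi(x)|$, where $|\cdot|$ is the Euclidean length.

\begin{lemma}\label{lem:rank}
Let $\ell\le n$ and $0<\lambda\le1/6$. There are an integer $k\ge0$ and a number $\Lambda>0$ such that the following hold for every integer $D\ge0$.
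\begin{enumerate}
\item[(a)] $h_{k+D}(\bits^\ell)\le e^{5D\sqrt\lambda}\,\Lambda$.
\item[(b)] Let $\mu\ge0$ be supported on $Z\subseteq\bits^\ell$. Let $\Phi:\bits^\ell\to\R^m$ be nowhere zero, with components of degree at most $D$. If $(\bx,\bx')$ is a $(1-\lambda)^2$-correlated pair, then
\[
\E[\mu]^2\le(n+1)^2\cdot\frac{h_{k+D}(Z)}{\Lambda}\cdot\E\big[\mu(\bx)\mu(\bx')\langle\bar\Phi(\bx),\bar\Phi(\bx')\rangle^2\big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=(1-\lambda)^2$, define $\kappa>0$ by $\cosh\kappa=1/\rho$, and let $z=e^{-\kappa}$. Then $2z/(1+z^2)=\rho$. Also $\kappa^2/2\le1/\rho-1\le3\lambda$, so $2\kappa\le5\sqrt\lambda$. Choose $k$ to maximize $\binom\ell kz^{2k}$, and put
\[
\Lambda=z^{-2k}(1+z^2)^\ell,\qquad h=\sum_{i\le k}\binom\ell i.
\]
The largest term of a binomial expansion is at least the average term, so $h\ge\binom\ell k\ge\Lambda/(n+1)$.

For (a), the number of sets $S$ with $|S|\le k+D$ is at most $\sum_Sz^{2(|S|-k-D)}=e^{2\kappa D}\Lambda$.

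For (b), let $K(x,x')=\sum_{|S|\le k}\chi_S(x)\chi_S(x')$. Then $K(x,x)=h$. Moreover $K(x,x')^2=\sum_Uc_U\chi_U(x)\chi_U(x')$, where
\begin{equation}\label{eq:cU}
0\le c_U=\#\{S:|S|\le k,\ |S\triangle U|\le k\}\le\sum_Sz^{|S|+|S\triangle U|-2k}=\Lambda\rho^{|U|}.
\end{equation}
Consider the symmetric matrix
\[
\Gamma(x,x')=2^{-\ell}\sqrt{\mu(x)\mu(x')}\;K(x,x')\,\langle\bar\Phi(x),\bar\Phi(x')\rangle.
\]
Each row is a polynomial in $x'$ of degree at most $k+D$, multiplied by the fixed function $\sqrt{\mu(x')}/|\Phi(x')|$. That function vanishes off $Z$, so $\rank\Gamma\le h_{k+D}(Z)$. The trace of $\Gamma$ is $h\,\E[\mu]$. Writing $F_{ab}=\mu\,\bar\Phi_a\bar\Phi_b$ and using~\eqref{eq:cU},
\[
\tr(\Gamma^2)=\sum_{a,b}\sum_Uc_U\widehat{F_{ab}}(U)^2\le\Lambda\sum_{a,b}\sum_U\rho^{|U|}\widehat{F_{ab}}(U)^2=\Lambda\,\E\big[\mu(\bx)\mu(\bx')\langle\bar\Phi(\bx),\bar\Phi(\bx')\rangle^2\big].
\]
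Cauchy--Schwarz on the eigenvalues gives $(\tr\Gamma)^2\le\rank\Gamma\cdot\tr(\Gamma^2)$. Together with $h\ge\Lambda/(n+1)$, this proves (b).
\end{proof}

\section{Local shattering}\label{sec:shatter}

\begin{definition}\label{def:rich}
A \emph{ramp of width $\eta$} is a function $\varphi(s)=\min\{1,\max\{0,(s-s_0)/\eta\}\}$ with $0\le s_0\le1-\eta$. A \emph{$(d,L)$-test} on a cube is a function $\varphi\circ y$, where $y$ is a degree-$d$ quotient and $\varphi$ is a ramp of width at least $2^{-L}$.

Given tests $t_1,\dots,t_M$, a point $u$ \emph{matches} $\sigma\in\{0,1\}^M$ if $t_k(u)=\sigma_k$ for at least $0.99M$ indices $k$. A subcube is \emph{rich} if every $\sigma\in\{0,1\}^M$ is matched by one of its points.
\end{definition}

\begin{theorem}[Local Shattering Theorem]\label{thm:shatter}
Let $d,L\ge1$ and $M\ge100\log n$ be integers. Let $t_1,\dots,t_M$ be $(d,L)$-tests on a cube of dimension at most $n$. Then
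\[
\Pr_{\bC\sim\calR_{n^{-3/4}}}[\bC\text{ is rich}]\le2^{-MS/48},\qquad\text{where }S=\Big\lfloor\frac{\log n}{16\log(1000dL)}\Big\rfloor.
\]
\end{theorem}

Theorem~\ref{thm:shatter-simple} is the case $L=d$ and $y_k=(1+2^{-d}p_k)/2$, with the ramp of width $2^{-d}$ centered at $1/2$.

\subsection{Separating the two sides of a test}

The following construction is Newman's~\cite{New64}.

\begin{lemma}\label{lem:newman}
For every $(d,L)$-test $t$ there is a nowhere-zero $\R^2$-valued polynomial $\Phi$, of degree at most $10dL$, such that $|\langle\bar\Phi(x),\bar\Phi(x')\rangle|\le1/100$ whenever $t(x)=1$ and $t(x')=0$.
\end{lemma}

\begin{proof}
Let $t=\varphi\circ y$ with $y=P/Q$, and put $s(x)=y(x)-s_0-\eta/2\in[-1,1]$. Then $s(x)\ge2^{-L-1}$ when $t(x)=1$, and $s(x)\le-2^{-L-1}$ when $t(x)=0$.

Let $N(s)=\prod_{i=0}^L(2^{-i}+s)^5$. If $2^{-L-1}\le s\le1$, then every ratio $|2^{-i}-s|/(2^{-i}+s)$ is at most $1$, and one of them is at most $1/3$. Hence $|N(-s)|\le3^{-5}N(s)$. Take
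\[
\Phi(x)=Q(x)^{5(L+1)}\big(N(s(x)),\,N(-s(x))\big).
\]
This is a polynomial of degree at most $5(L+1)d\le10dL$. It is nowhere zero because $N(|s|)>0$. When $t(x)=1$, the second coordinate of $\bar\Phi(x)$ is at most $3^{-5}$ in absolute value. When $t(x')=0$, the same holds for the first coordinate of $\bar\Phi(x')$. So the inner product is at most $2\cdot3^{-5}<1/100$ in absolute value.
\end{proof}

\subsection{One stage}

Fix $n,d,L,M$ as in Theorem~\ref{thm:shatter}, and set
\[
\lambda=(1000dL)^{-2},\qquad q=(\log n)/8\ge2.
\]
Let $\theta(\alpha)$ be the supremum of $\Pr_{\bC\sim\calR_\alpha}[\bC\text{ is rich}]$, taken over all cubes of dimension at most $n$ and all choices of $M$ many $(d,L)$-tests.

\begin{lemma}[One-stage local shattering]\label{lem:stage}
If $\alpha/\lambda\le n^{-5/8}$, then $\theta(\alpha)\le2^{-M/24}\,\theta(\alpha/\lambda)^{1-2/q}$.
\end{lemma}

\begin{proof}
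Fix a cube and tests $t_1,\dots,t_M$. Let $\calF$ be the family of rich subcubes and let $r=\Pr_{\bC\sim\calR_\alpha}[\bC\in\calF]$. We may assume $r>0$. Tests restrict to tests on subcubes, so in the notation of Lemma~\ref{lem:witness} we have $r(B)\le R:=\theta(\alpha/\lambda)$ for all $B$. Also $n4^q(\alpha/\lambda)^2\le n\cdot n^{1/4}\cdot n^{-5/4}=1$.

By the Gilbert--Varshamov bound, there is a code $\calC\subseteq\{0,1\}^M$ with minimum distance at least $M/4$ and $|\calC|\ge2^{M/6}$. For $\sigma\in\calC$, let $Z_\sigma$ be the set of points matching $\sigma$. Every rich subcube meets $Z_\sigma$. Lemma~\ref{lem:witness} gives $\mu_\sigma\ge0$, supported on $Z_\sigma$, with
\begin{equation}\label{eq:musigma}
\E[\mu_\sigma]=r,\qquad\|\T_{1-\lambda}\mu_\sigma\|_2^2\le e\,r\,R^{1-2/q}.
\end{equation}

Let $\Phi_k$ be the polynomial that Lemma~\ref{lem:newman} gives for $t_k$, and let $\Phi=\Phi_1\otimes\dots\otimes\Phi_M$. Its degree is at most $D=10dLM$, and $\bar\Phi=\bar\Phi_1\otimes\dots\otimes\bar\Phi_M$. Suppose $x\in Z_\sigma$ and $x'\in Z_\tau$ for distinct codewords $\sigma,\tau$. Then $\{t_k(x),t_k(x')\}=\{0,1\}$ for at least $M/4-M/50\ge M/5$ indices $k$. Therefore
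\[
\langle\bar\Phi(x),\bar\Phi(x')\rangle^2\le100^{-2M/5}\le2^{-M}.
\]

Put $\mu=\sum_{\sigma\in\calC}\mu_\sigma$, and let $(\bx,\bx')$ be $(1-\lambda)^2$-correlated. Using~\eqref{eq:musigma}, Cauchy--Schwarz and $|\calC|\le2^M$,
\begin{align*}
\E\big[\mu(\bx)\mu(\bx')\langle\bar\Phi(\bx),\bar\Phi(\bx')\rangle^2\big]
&\le\sum_\sigma\|\T_{1-\lambda}\mu_\sigma\|_2^2+2^{-M}\sum_{\sigma\ne\tau}\langle\T_{1-\lambda}\mu_\sigma,\T_{1-\lambda}\mu_\tau\rangle\\
&\le2|\calC|\,e\,r\,R^{1-2/q}.
\end{align*}
Now apply both parts of Lemma~\ref{lem:rank}, with $Z$ the whole cube. Since $\E[\mu]=|\calC|r$ and $5D\sqrt\lambda=M/20$, we get
\[
r\le2e(n+1)^2\,e^{M/20}\,2^{-M/6}\,R^{1-2/q}.
\]
Here $e^{M/20}\le2^{M/12}$. Also $2e(n+1)^2\le2^{M/24}$, because $M\ge100\log n$. The lemma follows.
\end{proof}

\subsection{Putting the stages together}

\begin{proof}[Proof of Theorem~\ref{thm:shatter}]
By the choice of $S$ we have $\lambda^{-S}\le n^{1/8}$. So Lemma~\ref{lem:stage} applies to $\alpha=n^{-3/4}\lambda^{-s}$ for each $s=0,\dots,S-1$. Chaining these inequalities, and using $\theta\le1$ at the end, gives
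\[
\log\theta(n^{-3/4})\le-\frac M{24}\sum_{s=0}^{S-1}(1-2/q)^s.
\]
Since $S\le q/4$, each term of the sum is at least $1/2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:quotient}: a gain in every Cauchy--Schwarz step}\label{sec:quotient}

We may assume $j>i_0$ and $S\ge1$, since otherwise the claimed bound is at least $1$. All box norms in this section are at rate $\alpha=n^{-3/4}$. Set
\[
\beta=2^{-\log^2n},\qquad m=2^{\lceil200\log^2n\rceil},\qquad L=\lceil\log^4n\rceil.
\]
Then $m^{-1/100}\le\beta^2$ and $m^{-j}\ge2^{-L}$. The hypothesis on $f$ reads $\|f\|_j\le\beta^{2^{j+1}}$. For $0\le i\le j$, define
\[
A_i=\max\big\{\|f\cdot(\varphi\circ y)\|_i:\ \varphi\text{ is a ramp of width }m^{-i}\big\}.
\]

Cut the sloped part of a ramp $\varphi$ into $m$ equal intervals, and let $\varphi_1,\dots,\varphi_m$ be the ramps whose sloped parts are these intervals. Then $\varphi=\frac1m\sum_a\varphi_a$. Moreover, for each $s$ at most one of the values $\varphi_a(s)$ lies outside $\{0,1\}$. The triangle inequality and the monotonicity of the box norms now give
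\[
|\E[fy]|=A_0\le A_1\le\dots\le A_j\le1.
\]
We show that this sequence in fact grows quickly.

\begin{lemma}[One step]\label{lem:step}
If $i_0\le i<j$ and $A_i\ge\beta$, then $A_{i+1}\ge2^{S/200}A_i$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:quotient} using Lemma~\ref{lem:step}]
If $A_{i_0}<\beta$ we are done, because $(j-i_0)S/200\le\log^2n$. Otherwise the lemma applies to every $i\in[i_0,j)$, and $1\ge A_j\ge2^{(j-i_0)S/200}A_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Let $\Omega=\{0,1\}^i$ and $M=|\Omega|=2^i\ge100\log n$. Let $\varphi$ attain $A_i$, and split it into $\varphi_1,\dots,\varphi_m$ as above. Choose indices $\ba_\omega\in[m]$ for $\omega\in\Omega$, uniformly and independently. Let $\bv$ and $\bC$ be as in~\eqref{eq:doubling}, independent of $\ba$.

For fixed $a$ and $v$, the functions
\[
t_\omega(u)=\varphi_{a_\omega}(y(v^\omega,u)),\qquad\omega\in\Omega,
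\]
are $M$ many $(d,L)$-tests on $X_{i+1}$. For $T\subseteq\Omega$, define
\[
\Delta_T(a,v,C)=\E_{\bu\in C}\Big[\prod_{\omega\in\Omega}f(v^\omega,\bu)\prod_{\omega\in T}t_\omega(\bu)\Big].
\]
Below, all expectations of $\Delta_T$ are over $(\ba,\bv,\bC)$. Averaging over $\ba$ restores $\varphi$ at every vertex, so~\eqref{eq:doubling} gives
\begin{equation}\label{eq:full}
A_i^M=\E[\Delta_\Omega],\qquad\E[\Delta_\Omega^2]\le A_{i+1}^{2M}.
\end{equation}
If $T\ne\Omega$, then some vertex carries $f$ alone, and all the other functions are bounded by $1$. So~\eqref{eq:doubling} also gives
\begin{equation}\label{eq:partial}
\E|\Delta_T|\le\|f\|_{i+1}\le\|f\|_j\le\beta^{2M}\qquad(T\ne\Omega).
\end{equation}
We split $\E[\Delta_\Omega]$ according to whether $\bC$ is rich for the tests $(t_\omega)$.

\paragraph{Rich subcubes.}
For every fixed $a$ and $v$, Theorem~\ref{thm:shatter} bounds the probability that $\bC$ is rich by $2^{-MS/48}$. By Cauchy--Schwarz and~\eqref{eq:full}, rich subcubes contribute at most $2^{-MS/96}A_{i+1}^M$.

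\paragraph{Other subcubes.}
Fix $a,v$ and a subcube $C$ that is not rich. Let $\sigma$ be a pattern matched by no point of $C$. As in the polynomial proof of the Sauer--Shelah lemma~\cite{Smo97}, consider
\[
\Psi(u)=\prod_{\omega:\,\sigma_\omega=1}t_\omega(u)\prod_{\omega:\,\sigma_\omega=0}(1-t_\omega(u))\in[0,1].
\]
Call $u$ \emph{blurred} if $t_\omega(u)\notin\{0,1\}$ for more than $M/100$ indices $\omega$. If $\Psi(u)\ne0$, then $t_\omega(u)=\sigma_\omega$ whenever $t_\omega(u)\in\{0,1\}$. Since no point of $C$ matches $\sigma$, the function $\Psi$ vanishes at every point of $C$ that is not blurred.

Expanding $\Psi$ gives $\pm\prod_{\omega\in\Omega}t_\omega$, plus products over proper subsets of $\Omega$ with coefficients in $\{0,\pm1\}$. Multiply this identity by $\prod_\omega f(v^\omega,u)$ and average over $u\in C$. We obtain
\[
|\Delta_\Omega(a,v,C)|\le\Pr_{\bu\in C}[\bu\text{ is blurred}]+\sum_{T\ne\Omega}|\Delta_T(a,v,C)|.
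\]
The right-hand side is nonnegative and does not depend on $\sigma$, so we may bound its expectation over all $(\ba,\bv,\bC)$. For fixed $v$ and $u$, the events $t_\omega(u)\notin\{0,1\}$ are independent over $\ba$, and each has probability at most $1/m$. So the first term has expectation at most $2^Mm^{-M/100}\le(2\beta^2)^M$. By~\eqref{eq:partial}, the second term also has expectation at most $(2\beta^2)^M$. The total contribution is at most $2(2\beta^2)^M\le\beta^M/2\le A_i^M/2$.

\medskip
Combining the two cases gives $A_i^M/2\le2^{-MS/96}A_{i+1}^M$. Hence $A_{i+1}\ge2^{S/96-1/M}A_i\ge2^{S/200}A_i$, as $S\ge1$ and $M\ge200$.
\end{proof}

\section{Proof of Theorem~\ref{thm:windows}: a random subcube meets few windows}\label{sec:windows}

We first show that Hilbert functions are nearly superadditive across a wide gap in the values of $|p|$. The point is that a nonsingular integer matrix has few very small singular values. The same observation underlies L\"uck's approximation theorem~\cite{Luc94}.

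\begin{lemma}\label{lem:split}
Let $p$ have degree at most $d$, and let $\tau>0$. Suppose that $|p|\le\tau2^{-n^3/2}$ on $Z_0\subseteq\bits^n$ and $|p|\ge\tau2^{n^3/2}$ on $Z_1\subseteq\bits^n$. Then for every $k\ge0$,
\[
h_{k+d}(Z_0\cup Z_1)\ge(1-2/n^2)\big(h_k(Z_0)+h_k(Z_1)\big).
\]
\end{lemma}

\begin{proof}
For $b=0,1$, choose a nonsingular square submatrix $E_b$, of size $h_k(Z_b)$, of the matrix $(\chi_S(x))_{|S|\le k,\,x\in Z_b}$. Let $E=\mathrm{diag}(E_0,E_1)$. Its size is $h=h_k(Z_0)+h_k(Z_1)\le2^n$.

Form an $h\times h$ matrix $E'$ as follows. Its columns are indexed by the chosen points. Its rows are the values of $\chi_S$ for the rows $S$ of $E_0$, and the values of $(p/\tau)\chi_S$ for the rows $S$ of $E_1$. Then multiply each column $x\in Z_1$ by $\tau/p(x)$. All the functions used have degree at most $k+d$, so $\rank E'\le h_{k+d}(Z_0\cup Z_1)$.

The diagonal blocks of $E'$ are $E_0$ and $E_1$, and its other entries are at most $2^{-n^3/2}$ in absolute value. So $E'-E$ has operator norm at most $2^{n-n^3/2}$. If the kernel of $E'$ has dimension $\nu$, then $E$ has at least $\nu$ singular values that are at most $2^{n-n^3/2}$. All singular values of $E$ are at most $2^n$, and their product is the positive integer $|\det E|$. Hence $1\le2^{nh-\nu n^3/2}$, which means $\nu\le2h/n^2$.
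\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:windows}]
Let $H=\lceil2d\log(n+1)\rceil$. By~\eqref{eq:weights} there are at most $2^H$ nonempty windows. Put $\lambda=(Hd)^{-2}$, and take $k$ and $\Lambda$ from Lemma~\ref{lem:rank} with $\ell=n$.

We first bound $\sum_th_k(W_t)$ from above. Consider only windows whose indices have a fixed parity. If a collection of these is divided into a lower part and an upper part, then the unions of the two parts satisfy the hypothesis of Lemma~\ref{lem:split}. By induction on $i$, halving the collection each time, a union $Z$ of at most $2^i$ such windows satisfies
\[
h_{k+id}(Z)\ge(1-2/n^2)^i\sum_{W_t\subseteq Z}h_k(W_t).
\]
Take $i=H\le n$, so that $(1-2/n^2)^i\ge1/2$, and add up over the two parities. By Lemma~\ref{lem:rank}(a),
\begin{equation}\label{eq:sumh}
\sum_th_k(W_t)\le4\,h_{k+Hd}(\bits^n)\le4e^5\Lambda.
\end{equation}

Now let $r_t$ be the probability that $\bB\sim\calR_{n^{-2/3}}$ meets $W_t$. Since $d\le n^{1/30}$, we have $n^{-2/3}/\lambda=O(n^{-8/15}\log^2n)\le n^{-1/2}/4$. So Lemma~\ref{lem:witness} applies to the family of subcubes meeting $W_t$, with $q=2$ and $R=1$. It gives $\mu\ge0$, supported on $W_t$, with $\E[\mu]=r_t$ and $\|\T_{1-\lambda}\mu\|_2^2\le er_t$. Lemma~\ref{lem:rank}(b), with $\Phi=1$ and $D=0$, then gives
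\[
r_t\le e(n+1)^2\,h_k(W_t)/\Lambda.
\]
Summing over $t$ and using~\eqref{eq:sumh}, we get $\sum_tr_t\le4e^6(n+1)^2$.
\end{proof}

\appendix

\section{Omitted proofs}\label{app:omitted}

\begin{proof}[Proof of Fact~\ref{fact:weights}]
Let $g$ be the PTF, and let $N\le(n+1)^d$ be the number of multilinear monomials of degree at most $d$. Consider the coefficient vectors of those $p$ with $g(x)p(x)\ge1$ for all $x$. They form a polyhedron in $\R^N$. It is nonempty: add a tiny positive constant to any representing polynomial and rescale. It contains no line, since the monomials are linearly independent, so it has a vertex. By Cramer's rule, each coordinate of the vertex is a ratio of determinants of $N\times N$ matrices with entries $\pm1$, and so is at most $N!$ in absolute value. The corresponding $p$ satisfies $1\le|p|\le N\cdot N!<2^{N^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prg}]
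We follow~\cite{NW94}. Let $m$ be the power of $2$ with $\log m=\lceil C\sqrt{\log D\cdot\log(n/\eps)}\rceil$, where $C$ is a large constant. The seed has $m^2$ bits, indexed by $\mathbb{F}_m\times\mathbb{F}_m$. Choose $n$ distinct polynomials over $\mathbb{F}_m$ of degree less than $r=\lceil\log n\rceil$. Their graphs have $m$ points each, and any two graphs share fewer than $r$ points. The $i$th output bit $\mathrm{Gen}_i$ is $\RW_m$ applied to the seed bits on the $i$th graph.

Let $g$ be a degree-$d$ PTF, and let $\bu_1,\dots,\bu_n$ be fresh uniform bits. Write
\[
g_\pm=g(\mathrm{Gen}_1,\dots,\mathrm{Gen}_{i-1},\pm1,\bu_{i+1},\dots,\bu_n).
\]
The $i$th step of the hybrid argument changes the expectation of $g$ by $\E[\mathrm{Gen}_i\cdot(g_+-g_-)]/2$. Fix the fresh bits and the seed bits outside the $i$th graph. Each earlier output then depends on fewer than $r$ of the remaining $m$ bits. So $g_+$ and $g_-$ are PTFs of degree at most $dr\le D$ in those bits.

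Since $d\le n$, we have $\log D\le2\log(n/\eps)$. For large $C$ this implies $D\le m^c$ and $\log m=O(C\log(n/\eps))$. Hence $\log(D\log m)=O(\log D+\log C)$, and so $c\log^2m/\log(D\log m)\ge\log(n/\eps)$ when $C$ is large enough. By Theorem~\ref{thm:main}, each of the $n$ steps changes the expectation by at most $\eps/n$. The running time is $\poly(n,m)=\poly(n/\eps)$. The last sentence of the theorem follows from the inequality of arithmetic and geometric means.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuits}]
For (i), suppose $\RW_n=\sign(g_1+\dots+g_s)$. Then $\RW_n\cdot(1+2g_1+\dots+2g_s)\ge1$ everywhere. Taking expectations, one of $1,g_1,\dots,g_s$ has correlation at least $1/(2s+1)$ with $\RW_n$. Now apply Theorem~\ref{thm:main}.

For (ii), we use the following theorem of~\cite{BRS91,Tar93}. For every $\mathsf{AC}^0$ circuit of size $s$ and depth $h$, and every $0<\delta<1/2$, there is a random real polynomial of degree $(\log(s/\delta))^{O(h)}$ that equals the circuit at each input with probability at least $1-\delta$. Apply this with $\delta=2^{-\log^2n}/s$ to each of the at most $s$ inputs of the threshold gate, and fix the randomness. We obtain a PTF of degree $(\log s)^{O(h)}$ that agrees with the given function on all but a $2^{-\log^2n}$ fraction of inputs. This degree is at most $n^c$ when $c_h$ is small enough, and Theorem~\ref{thm:main} applies.
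\end{proof}

\end{document}
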